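# Matrix Hedge regret with one matrix–vector product per trial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hazan, Kale and Warmuth (COLT 2010) asked whether the regret of Matrix Hedge can be attained in $O(n^2)$ time per trial. We show that it can. Oja's algorithm with one random *complex* step size satisfies the Hedge bound in expectation on every fixed loss sequence, with $\ln n$ replaced by $H_{n-1}<\ln n+0.58$. It uses one matrix–vector product per trial and $O(n)$ memory. The result extends to rank-$k$ PCA and to nonconvex spectral sets. Against adaptive adversaries, regret $O(\sqrt{T\ln n})$ requires $\Omega(T^{1/4})$ products per trial in high dimension, yet it is attainable with $\tilde O(n^2)$ amortized arithmetic operations per trial.

## 1. The problem and previous results

In trial $t=1,\dots,T$, a learner picks a unit vector $w_t\in\mathbb R^n$, possibly at random. A real symmetric matrix $0\preceq A_t\preceq I$ is then revealed, and the learner loses $w_t^\top A_tw_t$. Put $S=\sum_tA_t$. The *regret* is the total loss minus $L^*=\lambda_{\min}(S)$.

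In the gain version, the learner maximizes and competes with $\lambda_{\max}(S)$. In the rank-$k$ version (online PCA), it plays a rank-$k$ orthogonal projector $P_t$ and is scored by $\langle A_t,P_t\rangle=\operatorname{tr}(A_tP_t)$. An *oblivious* adversary fixes the sequence in advance. An *adaptive* adversary may choose $A_t$ using $w_1,\dots,w_{t-1}$.

Matrix Hedge [WK] has expected loss at most
$$\frac{\eta L^*+\ln n}{1-e^{-\eta}},$$
which gives the optimal regret $O(\sqrt{L^*\ln n}+\ln n)$. It needs a matrix exponential in each trial. Hazan, Kale and Warmuth [HKW] asked for this regret in $O(n^2)$ time per trial. The best previous results I know are listed below. Here $\omega$ is the matrix multiplication exponent and $\tilde O$ hides logarithms.

| Method | Regret | Work per trial |
|---|---|---|
| Matrix Hedge [WK] | $O(\sqrt{L^*\ln n}+\ln n)$ | $\tilde O(n^\omega)$ |
| Perturbed leader [GHM, KW] | $\tilde O(\sqrt{nT})$ | one eigenvector computation |
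| Compressed leader [AL] | $\tilde O(\sqrt T)$ | $\tilde O(\min\{n^2T^{1/4},n^\omega\})$ |
| Rank-one sketch [CDST] | $O(\sqrt{T\ln n})$ | $\tilde O(n^2T^{1/4})$ |
| **Theorem 2** (oblivious) | $O(\sqrt{L^*\ln n}+\ln n)$ | one product with $A_t$, plus $O(n)$ |
| **Theorem 4** (adaptive) | $O(\sqrt{T\ln n})$ | $\tilde O(n^2)$, amortized |

The methods of [AL, CDST] handle adaptive adversaries. They reduce a trial to roughly one eigenvector computation, but at the required accuracy this takes $\tilde O(T^{1/4})$ matrix–vector products.

For rank $k\le n/2$, the minimax regret for large $T$ is $\Theta(k\sqrt{T\ln(n/k)})$, attained using full eigendecompositions [NKW]. With one top-$k$ eigenvector computation per trial, [KW] obtains $2k\sqrt{nT}$, and $2n^{1/4}\sqrt{kT}$ for rank-one data.

Oja's update $w\leftarrow(I+\eta A_t)w$, followed by normalization, uses one product. It has small regret for i.i.d. matrices [AL] and for commuting matrices [G]. Zheng [Z] recently proved Garber's conjecture that it has linear regret in general, for every constant step size $\eta\ge0$, even against an oblivious adversary.

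**Related techniques.** Our extension to spectral sets (Theorem 3) is an online version of the spectral oracle of Qi, Wang and Zhang [QWZ], designed for offline Frank–Wolfe methods. They optimize over a nonconvex set defined by eigenvalues by separating a spectrum from an ordered orthonormal frame. The frame needs only as many columns as the spectrum has nonzero entries. They also show that a cheap surrogate can replace the exact oracle if it inherits the oracle's inequality.

Our algorithm also uses a frame. Its columns need not approximate eigenvectors, but they satisfy a similar inequality cumulatively, up to the Hedge error. The proof adapts the complex interpolation argument behind the multivariate Golden–Thompson inequality of Sutter, Berta and Tomamichel [SBT].

## 2. Results

We count exact arithmetic operations. A product of $A_t$ with a complex vector counts as one product; it amounts to two real ones. Eigenvalues $\lambda(\cdot)$ are listed in decreasing order. Let $H_m=\sum_{i=1}^m1/i$ and
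$$c_k=\sum_{j=1}^k(H_{n-j}-H_{j-1}).$$
Then $c_1=H_{n-1}$. Since $\sum_{j\le k}H_{j-1}=kH_k-k$, we have $0\le c_k\le k(H_n-H_k+1)\le k\ln(en/k)$.

**The frame algorithm.** Its parameters are a real $\eta\ne0$ and a rank $r\le n$.

1. Draw $\theta\in\mathbb R$ once, with density
$$\beta(\theta)=\frac{\pi}{2(1+\cosh\pi\theta)}.$$
Equivalently, $\theta=\pi^{-1}\ln(u/(1-u))$ with $u$ uniform on $(0,1)$. Set $b=e^{\eta(1+i\theta)/2}$.
2. Obtain $Q_1$ by Gram–Schmidt from an independent $n\times r$ standard complex Gaussian matrix.
3. After trial $t$, obtain $Q_{t+1}$ by Gram–Schmidt from
$$Q_t+(b-1)A_tQ_t.$$

Almost surely $b\notin\mathbb R$, so $I+(b-1)A_t$ is invertible and step 3 is well defined. Write $q_{t,j}$ for the columns of $Q_t$, and put $a_t(j)=q_{t,j}^*A_tq_{t,j}\in[0,1]$.

**Theorem 1 (frame inequality).** Fix $A_1,\dots,A_T$. For every $k\le r$ and every $U\in\mathbb R^{n\times k}$ with orthonormal columns,
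$$(e^\eta-1)\,\mathbb E\sum_{t=1}^T\sum_{j=1}^ka_t(j)\ \ge\ \eta\operatorname{tr}(U^\top SU)-c_k.\tag{1}$$

**Theorem 2 (the Hazan–Kale–Warmuth problem).** Let $1\le k<n$ and $\eta>0$. There are learners that play real rank-$k$ projectors, use $k$ products and $O(nk^2)$ further operations per trial, store $O(nk)$ numbers, and satisfy the following on every fixed sequence.

(a) For losses, with $L^*$ the loss of the best rank-$k$ projector,
$$\mathbb E[\text{loss}]\le\frac{\eta L^*+c_k}{1-e^{-\eta}}.$$
Given a positive bound $\hat L\ge L^*$, tuning $\eta$ gives expected regret at most $\sqrt{2\hat Lc_k}+c_k$.

(b) For gains, with $G^*$ the gain of the best rank-$k$ projector, the expected regret is at most $\eta G^*/2+c_k/\eta$.

The case $k=1$ of (a) answers the question of [HKW]. Part (b) gives the minimax order $k\sqrt{2T\ln(en/k)}$ in $O(kn^2)$ time per trial. For rank-one data we have $G^*\le T$, so it gives $\sqrt{2kT\ln(en/k)}$ in $O(nk^2)$ time per trial.

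Because (1) holds for all $k$ at once, it reduces learning over a spectral set to learning its spectrum. Let $\mathcal C\subset\{x\in\mathbb R^r:x_1\ge\dots\ge x_r\ge0\}$ be compact, not necessarily convex. Let $\mathcal K$ be the set of real symmetric matrices with spectrum $(x,0,\dots,0)$ for some $x\in\mathcal C$. Put
$$\rho=\max_{x\in\mathcal C}\|x\|_1,\qquad D=\max_{x\in\mathcal C}\sum_jx_j(H_{n-j}-H_{j-1})\le\rho H_{n-1}.$$

**Theorem 3 (spectral sets).** Suppose a learner on $\mathcal C$ has expected regret at most $R$ on every fixed sequence of linear gains in $[0,1]^r$. Then, for each $\eta>0$, there is a learner on $\mathcal K$ with expected regret at most
$$R+\eta\rho T/2+D/\eta$$
on every fixed sequence. Its additional cost per trial is $r$ products and $O(nr^2)$ operations.

For example, the oracle of [QWZ] for a spectral ball intersected with the spectrahedron returns a spectrum $x$ that does not depend on the objective. Taking $\mathcal C=\{x\}$ gives regret $\sqrt{2TH_{n-1}}$ over that nonconvex set. The number of products per trial is their thresholding rank, or one if that rank is zero.

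The last two results concern unit-vector plays against adaptive adversaries.

**Theorem 4 (adaptive upper bound).** Let $T\ge16\ln(4n)$ and $0<\delta<1$. There is a learner using $n^2T\operatorname{polylog}(nT/\delta)$ operations in total whose regret against any adaptive adversary is, with probability at least $1-\delta$, at most
$$\tfrac43\sqrt{T\ln(4n)}+\sqrt{\tfrac12T\ln(2/\delta)}+1.$$

This learner uses fast matrix multiplication. It cannot be matched using a few matrix–vector products per trial. In the *query model*, the learner sees the matrices only through queries: after trial $t$, a query $y\in\mathbb R^n$ returns all of $A_1y,\dots,A_ty$.

**Theorem 5 (adaptive lower bound).** There are absolute constants $c,C>0$ with the following property. Let $1\le R\le T/1152$ and $n\ge T^C$. If a learner makes at most $qT$ queries and has expected regret at most $R$ against every adaptive adversary, then
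$$q+1\ge c\sqrt{T/R}\,\ln n.$$

Taking $R=O(\sqrt{T\ln n})$ shows that the $\tilde O(T^{1/4})$ products of [AL, CDST] are optimal against adaptive adversaries, up to logarithms.

## 3. Proof of Theorem 1

**Lemma 6.** Let $p$ be a complex polynomial with $p(1)=1$ and $|p(z)|\le1$ for $|z|=1$. Then $\ln|p(b)|$ is integrable and
$$\mathbb E\ln|p(b)|^2\ge\eta\operatorname{Re}p'(1).$$

*Proof.* We use Hirschman's strengthening of the three-lines theorem [H]. If $f$ is bounded and continuous on $0\le\operatorname{Re}\zeta\le1$ and holomorphic inside, then for $0<s<1$,
$$\ln|f(s)|\le\frac{\sin\pi s}{2}\int_{\mathbb R}\left[\frac{\ln|f(i\theta)|}{\cosh\pi\theta-\cos\pi s}+\frac{\ln|f(1+i\theta)|}{\cosh\pi\theta+\cos\pi s}\right]d\theta .$$
Take $f(\zeta)=p(e^{\eta\zeta/2})$. Since $|f(i\theta)|\le1$, the first term is nonpositive. Hence
$$\frac{\ln|f(s)|}{s}\le\int_{\mathbb R}\frac{\sin\pi s}{2s(\cosh\pi\theta+\cos\pi s)}\,\ln|f(1+i\theta)|\,d\theta .$$

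Let $s\downarrow0$. Since $f(0)=1$, the left side tends to $\operatorname{Re}f'(0)=\frac\eta2\operatorname{Re}p'(1)$. The kernel on the right tends to $\beta(\theta)$, and it is at most $\pi/(2\cosh\pi\theta)$ for $s\le1/2$. The function $\ln|f(1+i\theta)|$ is periodic, with finitely many logarithmic singularities per period. Dominated convergence therefore applies, and the right side tends to $\mathbb E\ln|p(b)|$. ∎

**Lemma 7.** Let $M\in\mathbb C^{n\times n}$ be fixed and invertible, and let $Q$ consist of the first $k$ columns of $Q_1$. For $U$ as in Theorem 1,
$$\mathbb E\ln\det(Q^*M^*MQ)\ge\ln|\det(U^\top MU)|^2-c_k.$$

*Proof.* Let $\sigma_1,\dots,\sigma_k$ be the largest singular values of $M$, and let $V$ hold the corresponding right singular vectors. Then $M^*M\succeq V\operatorname{diag}(\sigma_j^2)V^*$ and $\prod_j\sigma_j\ge|\det(U^\top MU)|$. Thus
$$\det(Q^*M^*MQ)\ge|\det(U^\top MU)|^2\,|\det(V^*Q)|^2.$$

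If $\Gamma$ is the $n\times k$ Gaussian matrix that produced $Q$, then
$$|\det(V^*Q)|^2=|\det(V^*\Gamma)|^2/\det(\Gamma^*\Gamma).$$
By Gram–Schmidt, the Gram determinant of an $m\times k$ standard complex Gaussian matrix is a product of Gamma variables of shapes $m,m-1,\dots,m-k+1$. Its expected logarithm is therefore $\sum_{j\le k}(H_{m-j}-\gamma)$, where $\gamma$ is Euler's constant. Apply this to $V^*\Gamma$ with $m=k$ and to $\Gamma$ with $m=n$. This gives $\mathbb E\ln|\det(V^*Q)|^2=-c_k$. ∎

*Proof of Theorem 1.* Put
$$F_t(z)=I+(z-1)A_t,\qquad M(z)=F_T(z)\cdots F_1(z).$$
For $a\in[0,1]$, convexity gives $|1-a+az|^2\le1-a+a|z|^2$. Applying this to the eigenvalues of $A_t$ yields
$$F_t(z)^*F_t(z)\preceq I+(|z|^2-1)A_t.\tag{2}$$

*The comparator.* Let $p(z)=\det(U^\top M(z)U)$. Since $M(1)=I$ and $M'(1)=S$, we have $p(1)=1$ and $p'(1)=\operatorname{tr}(U^\top SU)$. For $|z|=1$, every $F_t(z)$ is a contraction by (2), so $|p(z)|\le1$. Lemma 6 gives
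$$\mathbb E\ln|\det(U^\top M(b)U)|^2\ge\eta\operatorname{tr}(U^\top SU).\tag{3}$$

*The learner.* The first $k$ columns produced by Gram–Schmidt depend only on the first $k$ input columns, so we may assume $r=k$. Write $F_t(b)Q_t=Q_{t+1}R_t$ with $R_t$ upper triangular. Then $M(b)Q_1=Q_{T+1}R_T\cdots R_1$.

Now use $\ln\det Y\le\operatorname{tr}(Y-I)$ for $Y\succ0$, followed by (2) with $|b|^2=e^\eta$:
$$\begin{aligned}
\ln\det\big(Q_1^*M(b)^*M(b)Q_1\big)&=\sum_t\ln\det(R_t^*R_t)\\
&=\sum_t\ln\det\big(Q_t^*F_t(b)^*F_t(b)Q_t\big)\\
&\le(e^\eta-1)\sum_t\operatorname{tr}(Q_t^*A_tQ_t).
\end{aligned}$$

The sequence is fixed, so $M(b)$ is independent of $Q_1$. Take expectations, apply Lemma 7 conditionally on $\theta$, and then apply (3). This proves (1). ∎

The counterexample in [Z] makes $M(z)$ a multiple of the identity at one real value of $z$. Inequality (3) shows that such cancellation cannot hide the comparator on average over our distribution of $b$.

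## 4. Real plays: proofs of Theorems 2 and 3

For one column $q=u+iv$, play $u/\|u\|$ with probability $\|u\|^2$, and $v/\|v\|$ otherwise. For real symmetric $A$, the expected score is $u^\top Au+v^\top Av=q^*Aq$. The next lemma handles any rank. As usual, we charge $O(m^3)$ for diagonalizing an $m\times m$ matrix; here $m\le2r$.

**Lemma 8.** Let $Q\in\mathbb C^{n\times r}$ have orthonormal columns $q_j$, and let $x_1\ge\dots\ge x_r\ge0$. In $O(nr^2)$ operations one can sample, in factored form, a real symmetric $X$ with spectrum $(x,0,\dots,0)$ such that
$$\mathbb E\langle A,X\rangle=\sum_jx_j\,q_j^*Aq_j$$
for every real symmetric $A$.

*Proof.* Let $Z=Q\operatorname{diag}(x)Q^*$ and $W=(Z+\bar Z)/2$. Then $\langle A,W\rangle=\langle A,Z\rangle$ for real symmetric $A$.

The real and imaginary parts of the $q_j$ span a real space of dimension $m$, with $r\le m\le2r$. Diagonalize $W=\sum_{i\le m}y_iu_iu_i^\top$ on this space, and pad $x$ with zeros to length $m$. On the complexification of this space, both $Z$ and $\bar Z$ have spectrum $x$. By Ky Fan's inequality, $y$ is majorized by $x$.

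The constructive Hardy–Littlewood–Pólya theorem [MOA, Lemma 2.B.1] now gives $y=T_{m-1}\cdots T_1x$, where each $T_i$ is a convex combination of the identity and a transposition. Finding the $T_i$ takes $O(m^2)$ operations. Replace each $T_i$ independently by one of its two permutations, with the corresponding probabilities. This gives a random rearrangement $x'$ of $x$ with $\mathbb Ex'=y$. Output $X=\sum_ix_i'u_iu_i^\top$, whose mean is $W$. ∎

*Proof of Theorem 2.* Take $r=k$ and round $Q_t$ by Lemma 8 with $x=(1,\dots,1)$.

(a) Run the frame algorithm with parameter $-\eta$, and let $U$ hold the bottom $k$ eigenvectors of $S$. Then (1) is the stated bound. For the tuning, write $e^\eta=1+\epsilon$. The inequality $\eta\le\sinh\eta$ gives $\eta/(1-e^{-\eta})\le1+\epsilon/2$. The expected regret is therefore at most $\epsilon\hat L/2+c_k/\epsilon+c_k$. Choose $\epsilon=\sqrt{2c_k/\hat L}$.

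(b) Run the algorithm with parameter $\eta$, and let $U$ hold the top $k$ eigenvectors. Combine (1) with
$$\frac{\eta}{e^\eta-1}\ge1-\frac\eta2,\qquad\frac1{e^\eta-1}\le\frac1\eta.\tag{4}$$
This gives the claim. ∎

*Proof of Theorem 3.* Run the frame algorithm with parameter $\eta$. In trial $t$, take $x_t$ from the vector learner, play the rounding of $(Q_t,x_t)$, and give the vector learner the gain vector $a_t$.

By von Neumann's trace inequality, the best gain in $\mathcal K$ is $G^*=\sum_jx_j^*\lambda_j(S)\le\rho T$ for some $x^*\in\mathcal C$. The vectors $a_t$ do not depend on the vector learner's choices. Conditioning on the frames shows that our expected gain is at least $\mathbb E\sum_t\langle x^*,a_t\rangle-R$.

For each $k$, apply (1) to the top $k$ eigenvectors of $S$ and multiply by $x_k^*-x_{k+1}^*\ge0$, where $x_{r+1}^*=0$. Summing over $k$ gives
$$(e^\eta-1)\,\mathbb E\sum_t\langle x^*,a_t\rangle\ge\eta G^*-D.$$
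Now apply (4). ∎

## 5. Proof of Theorem 4

An adaptive adversary can learn the frame, so each trial now needs fresh randomness. We generate the sketches of [CDST] in batches, using losses that are slightly out of date. We then correct each sketch with a local nonconvex oracle on the sphere.

### The local oracle

Write $N(a)=a/\|a\|$. For a unit vector $v$ and a symmetric matrix $B$, define
$$\phi(B,v)=\min_{\|y\|=1}\big\{y^\top By+\|y-v\|^2\big\}.$$

**Lemma 9.** Let $0\preceq B\preceq I/4$.

(a) The map $y\mapsto N(v-By)$ is a $\frac13$-contraction of the unit sphere. Its fixed point $x=x(B,v)$ is the minimizer above, and it is 2-Lipschitz in $v$.

(b) If $0\preceq A\preceq I$ and $\eta>0$, then $\eta\,x^\top Ax\le\phi(B+\eta A,v)-\phi(B,v)+\eta^2/3$.

(c) $\phi(B,v)\le-\ln(v^\top e^{-B}v)$.

*Proof.* (a) We have $\|v-By\|\ge3/4$ and $\|N(a)-N(a')\|\le\|a-a'\|/\sqrt{\|a\|\|a'\|}$. These give the contraction. For the fixed points $x,x'$ belonging to $v,v'$, they also give
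$$\|x-x'\|\le\tfrac43\|v-v'\|+\tfrac13\|x-x'\|,$$
which is the Lipschitz bound.

The fixed point satisfies $(B+\mu I)x=v$ with $\mu=\|v-Bx\|\ge3/4$. Let $h$ denote the objective. Completing the square shows that, for unit $y$,
$$h(y)-h(x)=(y-x)^\top(B+\mu I)(y-x)\ge\tfrac34\|y-x\|^2.\tag{5}$$

(b) For unit vectors $x,y$,
$$|y^\top Ay-x^\top Ax|=|(y-x)^\top(A-I/2)(y+x)|\le\|y-x\|.\tag{6}$$
Combine (5) and (6) with $\frac34s^2-\eta s\ge-\eta^2/3$.

(c) Let $Z=v^\top e^{-B}v$ and $y=e^{-B/2}v/\sqrt Z$. Work in an eigenbasis of $B$, omitting coordinates with $v_i=0$. Then $y_i/v_i>0$, and $\ln s\ge1-1/s$ gives
$$-\ln Z-y^\top By=2\sum_iy_i^2\ln\frac{y_i}{v_i}\ge2-2y^\top v=\|y-v\|^2.$$
Thus $h(y)\le-\ln Z$. ∎

### The ideal learner

Put $\ell=\ln(4n)$, $\eta=\sqrt{\ell/T}\le1/4$ and $\tau=\lfloor1/(4\eta)\rfloor$. Split the trials into blocks of length $\tau$; the last may be shorter.

For trial $t$, let $S'$ be the sum of the losses in earlier blocks. Let $B_t$ be $\eta$ times the sum of the earlier losses in the current block, so that $0\preceq B_t\preceq I/4$. With independent real standard Gaussian vectors $g_t$, define
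$$v(g)=N(e^{-\eta S'/2}g),\qquad x_t=x(B_t,v(g_t)).$$

Let $m_t$ be the mean of $x_t^\top A_tx_t$ over $g_t$, with all matrices held fixed. We claim that, for every sequence,
$$\sum_tm_t\le\lambda_{\min}(S)+\ell/\eta+\eta T/3.\tag{7}$$

We use the potential $\Psi(Y)=\mathbb E\ln(g^\top e^{-\eta Y}g)$, as in [CDST]. Consider a block of length $\tau'$ with total loss $\Delta$. Since the $g_t$ have the same law, we may compute all the $m_t$ using one common $g$. Lemma 9(b) then telescopes, and Lemma 9(c) gives
$$\eta\sum_{t\in\text{block}}m_t-\frac{\tau'\eta^2}3\le\mathbb E\,\phi(\eta\Delta,v(g))\le\Psi(S')-\mathbb E\ln\big(g^\top e^{-\eta S'/2}e^{-\eta\Delta}e^{-\eta S'/2}g\big).$$

The log-majorization form of the Golden–Thompson inequality [B, §IX.3] states that $\lambda(X+Y)$ is majorized by $\ln\lambda(e^{X/2}e^Ye^{X/2})$ for symmetric $X,Y$. The function $y\mapsto\mathbb E\ln\sum_ie^{y_i}g_i^2$ is symmetric and convex, so it is monotone under majorization. By rotation invariance of $g$, the last expectation in the display is therefore at least $\Psi(S'+\Delta)$.

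Summing over blocks gives $\eta\sum_tm_t\le\Psi(0)-\Psi(S)+\eta^2T/3$. Jensen's inequality gives $\Psi(0)\le\ln n$. Keeping only the bottom eigendirection of $S$ gives
$$\Psi(S)\ge-\eta\lambda_{\min}(S)-\gamma-\ln2\ge-\eta\lambda_{\min}(S)-\ln4,$$
because a standard normal $\xi$ has $\mathbb E\ln\xi^2=-\gamma-\ln2$. This proves (7).

### Implementation

We use three published facts.

- For a positive definite matrix, Lanczos with a random start finds the top eigenvalue to relative error $\epsilon$, with failure probability $\delta'$, in $O(\epsilon^{-1/2}\ln(n/\delta'))$ steps [KuW].
- An explicit polynomial of degree $O(\sqrt{(K+\ln(1/\epsilon))\ln(1/\epsilon)})$ approximates $e^{-s}$ within $\epsilon$ on $[0,K]$ [SV, Theorem 4.1].
- Two $m\times m$ matrices can be multiplied in $O(m^{5/2})$ operations [CW].

At the start of a block, put $Y=\eta S'/2$. Then $0\preceq Y\prec\kappa I$, where $\kappa=\eta T=\ell/\eta\le8\ell\tau$. Applying Lanczos to $\kappa I-Y$ gives a number $\sigma\in[\lambda_{\min}(Y)-2,\lambda_{\min}(Y)]$ in $\tilde O(\sqrt\tau)$ steps, with failure probability at most $\delta/(4T)$.

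Draw all of the block's vectors $g_t$ privately. Let $u$ be a bottom unit eigenvector of $Y$, and put $s=\delta/(4T\sqrt n)$. For each $t$ we have $|u^\top g_t|\ge s\|g_t\|$, except with probability at most $s\sqrt n=\delta/(4T)$. On these events,
$$\|e^{-(Y-\sigma I)}g_t\|\ge e^{-2}s\|g_t\|.$$

Let $p$ approximate the function $e^{-(\cdot)}$ on $[0,\kappa+2]$ within $s/(8e^2T)$. Its degree is $d=\tilde O(\sqrt\tau)$. Since $\|N(a)-N(a')\|\le2\|a-a'\|/\|a\|$, the vector $\tilde v_t=N(p(Y-\sigma I)g_t)$ is within $1/(4T)$ of $v(g_t)$.

We compute all the $\tilde v_t$ of the block together.

- If $\tau\le n$, this takes $d$ products of an $n\times n$ matrix with an $n\times\tau$ matrix. Using $\tau\times\tau$ tiles, each costs $O((n/\tau)^2\tau^{5/2})=O(n^2\sqrt\tau)$.
- If $\tau>n$, form $p(Y-\sigma I)$ in $O(dn^{5/2})$ operations, and then apply it to each $g_t$.

In both cases the cost is $\tilde O(n^2\tau)$ per block.

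In trial $t$, run $O(\ln T)$ iterations of Lemma 9(a) with $(B_t,\tilde v_t)$, and play the result $w_t$. This costs $O(n^2\ln T)$. With probability at least $1-\delta/2$, we have $\|w_t-x_t\|\le1/T$ for all $t$. By (6), the total loss then exceeds $\sum_tx_t^\top A_tx_t$ by at most 1.

Although the $g_t$ are drawn in batches, no play before trial $t$ depends on $g_t$. Hence $g_t$ is independent of $A_1,\dots,A_t$ and of the earlier Gaussians. The variables $x_t^\top A_tx_t-m_t$ are therefore martingale differences, each lying in a predictable interval of length one. By the Hoeffding–Azuma inequality, their sum is at most $\sqrt{\frac12T\ln(2/\delta)}$ with probability at least $1-\delta/2$. Together with (7), this proves Theorem 4. ∎

## 6. Proof of Theorem 5

We use the main theorem of Simchowitz, El Alaoui and Recht [SER].

> There are absolute constants $\alpha,\alpha'>0$ such that, for $r\ge1$, $0<\epsilon\le1/2$ and $n\ge\operatorname{poly}(r,1/\epsilon)$, there is a distribution on symmetric $n\times n$ matrices $M$ with the following property. An algorithm making at most $\alpha r\ln n/\sqrt\epsilon$ adaptive products with $M$ has probability at most $\exp(-n^{\alpha'})$ of finding an orthonormal $V\in\mathbb R^{n\times r}$ with
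> $$\operatorname{tr}(V^\top|M|V)\ge(1-\epsilon/12)\sum_{i\le r}\lambda_i(|M|).\tag{8}$$

Their matrix is a GOE matrix $W$, normalized so that $\|W\|\to2$, plus a positive semidefinite spike. It is conditioned on an event on which $\|W\|\le\lambda_r(M)\le\lambda_1(M)\le6$ [SER, §2]. Thus $\|M\|\le6$, and $\lambda_i(|M|)=\lambda_i(M)$ for $i\le r$. Also $\lambda_r(M)\ge1$ with probability $1-o(1)$ as $n\to\infty$.

*The reduction.* Replacing $A_t$ by $I-A_t$, we may work with gains. Put $A=(M+6I)/12$, $r=T^2$ and $\epsilon=576R/T\le1/2$. Run $T$ independent copies of the learner in succession, each for $T$ trials, while building one orthonormal list $v_1,\dots,v_r$.

Before each trial, let $\Pi$ project onto the orthogonal complement of the current list. Use $\Pi A\Pi$ as the gain matrix. This is a valid adaptive adversary. When the learner plays $w$, append $v=N(\Pi w)$ to the list; if $\Pi w=0$, append any unit vector in the range of $\Pi$. Since $A\succeq0$, the learner's gain is at most $v^\top Av$.

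Compute and store $Av$ for each appended vector. Any learner query $y$ can then be answered from $Ay$ and the stored products. The whole simulation therefore uses at most $(q+1)r$ products with $M$.

*Quality of the output.* The last projector used for the $j$th copy has codimension $jT-1$. Its range therefore contains a unit vector $u$ with $u^\top Au\ge\lambda_{jT}(A)$. All earlier projectors also fix $u$. By the regret guarantee, this copy has expected gain at least $T\lambda_{jT}(A)-R$.

Since the eigenvalues of $A$ are decreasing and lie in $[0,1]$,
$$\sum_{j\le T}T\lambda_{jT}(A)\ge\sum_{i\le r}\lambda_i(A)-T.$$
Let $V=[v_1,\dots,v_r]$. For each fixed $M$ we obtain
$$\mathbb E\Big[\sum_{i\le r}\lambda_i(M)-\operatorname{tr}(V^\top MV)\Big]\le12T(R+1)\le\frac{r\epsilon}{24}.$$

The bracket is nonnegative by Ky Fan's inequality. By Markov's inequality, it is at most $r\epsilon/12$ with probability at least $1/2$. If also $\lambda_r(M)\ge1$, then (8) holds, because $|M|\succeq M$.

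The simulation thus succeeds with probability at least $1/2-o(1)$. For $C$ large enough, the cited theorem applies and this probability exceeds $\exp(-n^{\alpha'})$. Hence $(q+1)r>\alpha r\ln n/\sqrt\epsilon$, which proves the claim. ∎

## 7. Scope

Theorems 1–3 are bounds in expectation for fixed sequences. Theorem 5 shows that their product count cannot be retained against adaptive adversaries. Theorem 4 gives a bound in terms of $T$; I do not claim a small-loss bound in that setting. For rank-one data, Theorem 2 is a factor $O(\sqrt{\ln(en/k)})$ above the minimax rate $\sqrt{kT}$. Finite-precision effects are not analyzed.
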